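\documentclass[11pt,fleqn]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{center}\Large\bf
The local-global principle for thin semigroups\\
of large critical exponent in $\SL_n(\Z)$, $n\ge3$
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider Zariski dense Schottky semigroups of positive matrices in
$\SL_n(\Z)$, $n\ge 3$, whose critical exponent is close to the maximal value
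$n$. We prove that a matrix coefficient of such a semigroup takes every
sufficiently large value that is not excluded by congruences. The proof is a
circle method that needs no spectral gap. For $n=3$ the minor arcs are
borderline, and we treat them by dispersion and Weil's bound. As an
application we obtain the analogue of Zaremba's conjecture for Brun's
algorithm on three integers.
\end{abstract}

\section{Introduction}
In 2014, Bourgain and Kontorovich \cite{BK1} proved that almost every positive
integer is the denominator of a continued fraction with partial quotients at
most $50$. This progress on Zaremba's conjecture is one case of a general
problem, see \cite{Kon1}. Let $\Gamma$ be a thin group or semigroup of integer
matrices and let $v_0,w_0$ be integer vectors. An integer is
\emph{represented} if it equals $v_0\cdot\gamma w_0$ for some
$\gamma\in\Gamma$, and \emph{admissible} if it is congruent to a represented
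integer modulo every $r$. The local-global problem asks whether every large
admissible integer is represented, provided that $\Gamma$ grows fast enough.

The methods of \cite{BK1,BK2,BK3} give this for a set of density one. The
exceptional set can be infinite, as was shown for Apollonian packings in
\cite{HKRS} and for semigroups in $\SL_2(\Z)$ in \cite{RS}. In both cases the
reason is quadratic reciprocity. Results without an infinite exceptional set
are rare. Kontorovich \cite{Kon2} proved one for Soddy sphere packings, where
an arithmetic subgroup supplies a quaternary quadratic form. Shkredov
\cite{Shk} and Zhang \cite{Zha} recently announced a proof of Zaremba's
conjecture itself. We do not use their work.

In this paper we solve the local-global problem for Schottky semigroups in
$\SL_n(\Z)$, $n\ge3$, of large critical exponent. The precise statement is
Theorem \ref{main} in section 2. We know of no earlier theorem of this kind
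for a general class of thin semigroups. Table \ref{tab} compares it with the
work above.

We cut a long word in two, so that the equation becomes $v\cdot w=q$, with $v$
and $w$ in rather dense subsets of two boxes. Section 3 treats the minor arcs
for arbitrary such subsets, by Linnik's dispersion method \cite{Lin}. In
section 4 we pass through the major arcs one scale at a time. At each scale we
use only the two ends of the word, and only through their density. The theorem
is proved in section 5, and section 6 contains the application to Brun's
algorithm.

The idea of multiplying pigeonholed blocks of varying size is taken from
\cite{BK1}. Frolenkov and Kan \cite{FK} showed that spectral theory can be
avoided in a positive proportion version of that result.

\begin{table}[ht]
\begin{center}
\begin{tabular}{|p{5.6cm}|p{5.6cm}|}\hline
Setting & Admissible integers represented\\ \hline\hline
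Continued fraction semigroups of large exponent &
density one \cite{BK1}\\ \hline
Apollonian packings &
density one \cite{BK3}, but in general not all large ones \cite{HKRS}\\ \hline
Soddy sphere packings & all large ones \cite{Kon2}\\ \hline
Schottky semigroups of large exponent in $\SL_n(\Z)$, $n\ge3$ &
all large ones (Theorem \ref{main})\\ \hline
\end{tabular}
\end{center}
\caption{Local-global results for thin groups and semigroups.}\label{tab}
\end{table}

\section{Schottky semigroups}
Throughout, $n\ge3$, $e(x)=e^{2\pi ix}$, $c_r$ is the Ramanujan sum, and $\tau$
is the divisor function. Vectors carry the Euclidean norm and matrices the
operator norm. We put $\mathcal C=(0,\infty)^n$.

\subsection{Definition and main result}
\begin{definition}
A \emph{Schottky semigroup} is a semigroup $\Gamma$ generated by finitely many
matrices $g_i\in\SL_n(\Z)$ with positive entries, such that the cones
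$g_i\mathcal C$ are pairwise disjoint and the cones $g_i^t\mathcal C$ are
pairwise disjoint. Its \emph{critical exponent} is
\[
\delta=\limsup_{T\to\infty}
\frac{\log\#\{\gamma\in\Gamma:\|\gamma\|\le T\}}{\log T}.
\]
\end{definition}

Such a semigroup is free, and a word $\gamma$ has length $O(\log\|\gamma\|)$.
Distinct words of equal length have disjoint cones $\gamma\mathcal C$, and
also disjoint cones $\gamma^t\mathcal C$. Hence for $w\in\mathcal C$ the maps
$\gamma\mapsto\gamma w$ and $\gamma\mapsto\gamma^tw$ are injective on the words
of a given length. In particular $\delta\le n$, whereas the exponent of
$\SL_n(\Z)$ is $n^2-n$.

\begin{theorem}\label{main}
Let $n\ge3$ and $\eps=10^{-4}/n$. Let $\Gamma\subset\SL_n(\Z)$ be a Schottky
semigroup that is Zariski dense in $\SL_n$ and has $\delta>n-\eps$. Let
$v_0,w_0\in\Z^n$ be primitive with non-negative entries. Then every
sufficiently large admissible integer $q$ is represented. More precisely, as
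$q\to\infty$ through the admissible integers,
\[
\#\{\gamma\in\Gamma: v_0\cdot\gamma w_0=q\}\ge q^{\delta-1-o(1)}.
\]
\end{theorem}

The exponent $\delta-1$ is the true one on average over $q$. Until the end of
section 5 we assume the hypotheses of the theorem. We use three known results.
\begin{itemize}
\item \textbf{Strong approximation} \cite{Wei}. The closure of a finitely
generated Zariski dense subgroup of $\SL_n(\Z)$ in $\SL_n(\widehat\Z)$ is open.
A closed subsemigroup of a compact group is a group, so the closure
$\mathbb G$ of $\Gamma$ is an open subgroup.
\item \textbf{Benoist's theorem} \cite{Ben}. The logarithms of the spectral
radii of the elements of a Zariski dense subsemigroup of $\SL_n(\R)$ generate a
dense subgroup of $\R$.
\item \textbf{Weil's bound} \cite{Weil}. If $F$ is a non-constant rational
function over $\mathbb F_p$ with at most four poles, all simple, then
$\sum_z e(F(z)/p)\ll\sqrt p$, the sum being over the $z$ that are not poles.
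\end{itemize}

Fix $h\in\Gamma$. Replacing $v_0,w_0$ by $h^tv_0,hw_0$ does not change the
admissible integers, since $\mathbb G$ is a group. So we may assume that
$v_0,w_0\in\mathcal C$.

\subsection{Elements of prescribed size}
Let $\lambda$ be the Perron root of $h$ and let $\Pi=\lim\lambda^{-k}h^k$. This
is a projection of rank one with positive entries. We say that a matrix has
\emph{size $t$ up to $\vartheta$} if each of its entries is within a factor
$e^{\pm\vartheta}$ of the corresponding entry of $t\Pi$. Under multiplication
of matrices the sizes multiply and the errors add.

\begin{lemma}\label{blocks}
Let $\eta>0$. There is $c>0$ such that for every large $T$ there are
$t\in[T/\lambda,T]$ and a set $\Omega\subset\Gamma$ of at least
$T^{\delta-\eta}$ words of equal length, all of size $t$ up to $T^{-c}$.
\end{lemma}
\begin{proof}
For arbitrarily large $T_1$ there are $T_1^{\delta-o(1)}$ words of one length
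with norm at most $T_1$. Their products show that, for all $T\to\infty$, at
least $T^{\delta-o(1)}$ words have norm at most $T$. So at least
$T^{\delta-\eta/2}$ words $\omega$ have norm at most $T^{1-\eta/(4n)}$.

Write $\Pi\omega\Pi=t(\omega)\Pi$. By pigeonholing, at least $T^{\delta-\eta}$
of these words have the same length and have $\log t(\omega)$ in one interval
$[\log t_0,\log t_0+T^{-\eta/4}]$. Choose $k,k'$ with $|k-k'|\le1$ and
$t=\lambda^{k+k'}t_0\in[T/\lambda,T]$. Then $k,k'\gg\log T$, and
$\lambda^{-k}h^k\to\Pi$ exponentially fast. The words $h^k\omega h^{k'}$ have
the required properties.
\end{proof}

\begin{lemma}\label{directions}
Let $\Omega$ be as in Lemma \ref{blocks}, let $C\ge1$ and $1\le U\le T$, and
let $x$ be a unit vector. Consider the $\gamma\in\Omega$ for which there is
$y\in[1,C]^n$ such that $\gamma y/|\gamma y|$ is within $C/U$ of $x$. Their
number is $O_C(T^n/U)$.
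\end{lemma}
\begin{proof}
The sections of the cones $\gamma\mathcal C$ by the hyperplane $\sum x_i=1$ are
disjoint simplices of volume $\asymp T^{-n}$, since $\det\gamma=1$ and all
column sums are $\asymp T$. The point $y'$ of the simplex in the direction of
$\gamma y$ has barycentric coordinates $\gg1$. So the simplex contains an
ellipsoid with centre $y'$ and volume $\asymp T^{-n}$.

All $n-1$ axes of this ellipsoid are $O(1)$, and the shortest is
$O(T^{-n/(n-1)})=O(1/U)$. Hence the part of the ellipsoid within $1/U$ of $y'$
has volume $\gg T^{-n}U^{2-n}$. These parts are disjoint and lie in one ball of
volume $O(U^{1-n})$.
\end{proof}

\begin{lemma}\label{seed}
Let $r\ge1$ and $\vartheta>0$. For every large $T$ and every $g\in\mathbb G$
there is $s\in\Gamma$ with $s\equiv g\pmod r$ and of size $T$ up to
$\vartheta$.
\end{lemma}
\begin{proof}
Let $m=\#\SL_n(\Z/r)$. By Benoist's theorem there are $h_1,\dots,h_l\in\Gamma$,
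with Perron roots $\lambda_i$, such that the numbers $a_i=m\log\lambda_i$
generate a $\vartheta/4$-dense subgroup of $\R$. For every $A$, the sums
$\sum k_ia_i$ with all $k_i\ge A$ are then $\vartheta/2$-dense in a half-line.
To see this, take finitely many elements of the subgroup that are
$\vartheta/2$-dense in $[0,a_1]$, add a large multiple of $\sum a_i$, and then
add multiples of $a_1$.

Choose $\gamma_0\in\Gamma$ with $\gamma_0\equiv g\pmod r$ and put
\[
s=h^{mA}\gamma_0h_1^{mk_1}\cdots h_l^{mk_l}h^{mA}.
\]
Then $s\equiv g\pmod r$. If $A$ is large, the Perron-Frobenius theorem shows
that $s$ has size $c_0\lambda^{2mA}\exp(\sum k_ia_i)$ up to $\vartheta/2$,
where $c_0>0$ does not depend on the $k_i$. Only finitely many classes of $g$
occur.
\end{proof}

\subsection{Congruences}
Let $\mathcal P_p$ be the set of primitive vectors of $\Z_p^n$, and give
$\mathcal P=\prod_p\mathcal P_p$ its uniform probability measure. Let
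$H_{p^k}$ be the space of functions of $w\bmod p^k$ on $\mathcal P_p$ that are
orthogonal to the functions of $w\bmod p^{k-1}$. Taking tensor products, with
the constants at the primes not dividing $s$, we get an orthogonal
decomposition $L^2(\mathcal P)=\bigoplus_{s\ge1}H_s$. Let $\mathcal T_r$ be the
operator on $L^2(\mathcal P)$ with kernel $c_r(v\cdot w-q)$.

\begin{lemma}\label{local}
The following hold uniformly in $q$.
\begin{enumerate}
\item[\rm(a)] For $1\le R<R'$, the operator $\sum_{R<r\le R'}\mathcal T_r$
preserves each $H_s$, vanishes on $H_s$ for $s>R'$, and has norm
$O(R^{-1/2})$.
\item[\rm(b)] If $q$ is admissible and $R$ is large in terms of $\Gamma$, then
\[
\mathfrak S_R:=\sum_{r\le R}\int_{\mathbb G}c_r(v_0\cdot gw_0-q)\,dg\asymp1 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The operator $\mathcal T_r$ is the tensor product of local operators for
the $p^k\,\|\,r$ and of the projections onto the constants at the other primes.
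The local kernels are symmetric.

For $k\ge2$, $p\nmid a$ and $v$ primitive, $e(av\cdot w/p^k)$ has mean zero on
each class of $w$ modulo $p^{k-1}$. So the local operator lives on $H_{p^k}$.
For $k=1$ it preserves $H_p$, and it acts on the constants by
$\mu_p=-c_p(q)/(p^n-1)$, where $|\mu_p|\le p^{-2}$. The Fourier matrix of
$(\Z/p^k)^n$ has norm $p^{kn/2}$. Hence in both cases the local operator has
norm at most
\[
\varphi(p^k)\,p^{-kn/2}(1-p^{-n})^{-1}\le p^{-k/2}.
\]
It follows that $\mathcal T_r$ vanishes on $H_s$ unless $r=sm$, and then has
norm at most $s^{-1/2}m^{-2}$ there. Finally
$\sum_{m>R/s}s^{-1/2}m^{-2}\le R^{-1/2}\sum_m m^{-3/2}$.

(b) Let $\mathbb G$ contain the principal congruence subgroup of level $B$.
Write $r=r_1r_2$ with $r_1\mid B^\infty$ and $(r_2,B)=1$. The $r$th term of
$\mathfrak S_R$ is the product of the terms for $r_1$ and $r_2$. The term for
$r_2$ is $\prod_{p\mid r_2}\mu_p$ if $r_2$ is squarefree, and zero otherwise.
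The term for $r_1$ vanishes unless $r_1\mid B$, because $v_0\cdot gw_0$ is
uniformly distributed in its class modulo $B$. Therefore
\[
\mathfrak S_R=B\cdot\Pb\big(v_0\cdot gw_0\equiv q\bmod B\big)
\prod_{p\nmid B}(1+\mu_p)+O(1/R).
\]
The probability is at least $1/\#\SL_n(\Z/B)$ if $q$ is admissible.
\end{proof}

\section{The minor arcs}
Fix a smooth even function $\psi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and is
supported in $[-2,2]$. For $R,K\ge1$ put
\[
M(\theta)=\sum_{a/r}\psi\Big(\frac qK\Big(\theta-\frac ar\Big)\Big),
\]
where $a/r$ runs over the reduced fractions with $r\le R$. Define
\begin{equation}\label{Phi}
\Phi_{R,K}(m)=\int_0^1M(\theta)e(\theta m)\,d\theta
=\frac Kq\,\widehat\psi\Big(\frac{Km}q\Big)\sum_{r\le R}c_r(m).
\end{equation}
Let $\kappa=1/300$. Put $\sigma=2-\kappa$ if $n=3$ and $\sigma=5/2$ if $n\ge4$,
and define $X$ and $Y$ by $XY=q$, $X=Y^\sigma$.

\begin{proposition}\label{minor}
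Let $1\le R\le Y^\kappa$ and $R^5\le K\le2R^5$, and put
$\Delta(m)=1_{m=0}-\Phi_{R,K}(m)$. Let $f$ be supported on the $v\in\Z^n$ with
$|v|\le CX$, let $g$ be supported on the primitive $w\in\Z^n$ with $|w|\le CY$,
and let $|f|,|g|\le1$. Then
\[
\sum_{v,w}f(v)g(w)\Delta(v\cdot w-q)\ll_C q^{n-1+o(1)}R^{-1/2}.
\]
\end{proposition}

The proof takes up the rest of this section.

\subsection{Dispersion}
Take a Schwartz function $\Psi\ge0$ on $\R^n$ with $\Psi\ge1$ on the ball of
radius $C$ and with $\widehat\Psi$ supported in the unit ball. By the
Cauchy-Schwarz inequality in $v$ it is enough to prove that
\begin{equation}\label{goal}
\sum_{w,w'}g(w)\overline{g(w')}\,\cK(w,w')\ll q^{o(1)}X^{n-2}Y^{2n-2}/R,
\end{equation}
where $\cK(w,w')=\sum_v\Psi(v/X)\Delta(v\cdot w-q)\Delta(v\cdot w'-q)$.
For large $q$ the arcs in $M$ are disjoint, so $\widetilde M=1-M$ takes values
in $[0,1]$. Poisson summation gives
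\begin{equation}\label{poisson}
\cK=X^n\sum_{k\in\Z^n}\iint_{[0,1]^2}\widetilde M(\theta)\widetilde M(\theta')\,
\widehat\Psi\big(X(k-\theta w+\theta'w')\big)\,e((\theta'-\theta)q)\,
d\theta\,d\theta'.
\end{equation}

Suppose that $w'=\pm w$. If $|k-\theta w|\le1/X$, then $|k\wedge w|<1$, so
$k\in\Z w$. Hence $\cK\ll X^{n-1}/|w|$, and these pairs contribute
$O(X^{n-1}Y^{n-1})$. This is acceptable, since $X/Y^{n-1}\le Y^{-\kappa}$.

From now on $w$ and $w'$ are independent. Put
\[
A=|w\wedge w'|,\qquad D=\gcd(w\wedge w'),\qquad b=\gcd(w'-w),
\]
where the gcd of a vector is that of its coordinates. We unfold
(\ref{poisson}) to a sum over $k\in\Z^n/(\Z w+\Z w')$ of integrals over $\R^2$.
Each integral, with the factor $X^n$, is $O(X^{n-2}/A)$. We write
$\cK=\cK_0+\cK_1$, where $\cK_0$ collects the $k$ in the plane spanned by $w$
and $w'$.

\subsection{The frequencies in the plane}
We need a counting lemma.

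\begin{lemma}\label{count}
Let $u\in\Z^n$ be primitive with $|u|\ll Y$, let $r\ge1$, and let
$0<d_0\ll Y$. Write $d(w)$ for the distance from $w$ to $\R u$. Sum over the
$w\in\Z^n$ with $|w|\le CY$, $0<d(w)\le d_0$ and $r\mid w\wedge u$. Then
\[
\sum_w\frac1{d(w)}\ll Y\Big(\frac{d_0^{\,n-2}}{r^2}+\frac{\log Y}r\Big).
\]
\end{lemma}
\begin{proof}
The projection $\Lambda$ of $\Z^n$ to $u^\perp$ has covolume $1/|u|$ and
successive minima at most $1$. So the product of its first $j$ minima is
$\gg1/|u|$ for every $j$. Hence $r\Lambda$ has $O(|u|(d/r+(d/r)^{n-1}))$
non-zero points of norm at most $d$. Each $w$ in the sum projects to such a
point, and each point has $O(Y/|u|)$ preimages $w$. Now sum over dyadic $d$
between $1/|u|$ and $d_0$.
\end{proof}

The $k$ in the plane are the vectors $\alpha w-\alpha'w'$, where
$(\alpha,\alpha')$ runs over a subgroup of order $D$ of $(\R/\Z)^2$. Since $w$
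and $w'$ are primitive, both projections of this subgroup are injective. So
$\alpha$ runs over $D^{-1}\Z/\Z$ and $\alpha'=\chi\alpha$, where $\chi$ is a
unit modulo $D$ with $w\equiv\chi w'\pmod D$. In particular $(D,1-\chi)$
divides $b$. Summing over the $\alpha$ with exact denominator $r\mid D$ we get
\begin{equation}\label{ram}
\Big|\sum_\alpha e((\alpha'-\alpha)q)\Big|=|c_r((1-\chi)q)|\le(D,q)\,b.
\end{equation}
Substitute $\theta=\alpha+\beta$ and $\theta'=\alpha'+\beta'$. On the support
of the integrand we have $|\beta|,|\beta'|\ll Y/(XA)$. Call the pair $(w,w')$
\emph{narrow} if $A<C_1Y^2/K$, for a large constant $C_1$.

If the pair is not narrow, then $|\beta|,|\beta'|\le K/q$. So
$\widetilde M(\theta)\widetilde M(\theta')$ equals $0$ for $r\le R$. It equals
$1$ for $r>R$, because then $\alpha$ and $\alpha'$ are at distance at least
$1/(DR)>3K/q$ from the fractions in $M$.

If the pair is narrow, we expand $(1-M(\theta))(1-M(\theta'))$. To the term $1$
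we apply (\ref{ram}) for $r>R$ and the trivial bound for $r\le R$. In the other
three terms, at most $R^2$ values of $\alpha$ contribute for given
$\beta,\beta'$, since each arc is shorter than $1/D$.

In both cases we obtain
\begin{equation}\label{K0}
\cK_0\ll q^{o(1)}\frac{X^{n-2}}A
\Big((D,q)\,b\,1_{D>R}+R^2\,1_{\rm narrow}\Big).
\end{equation}

To sum the first term, write $w'-w=bu$ with $u$ primitive. Then
$A=b|u|d(w)$ and $D=bD'$ with $D'=\gcd(w\wedge u)\ll Y^2$, and
$(D,q)\le(b,q)(D',q)$. We use
\[
\sum_{|u|\ll Y/b}\frac1{|u|}\ll\Big(\frac Yb\Big)^{n-1},\qquad
\sum_{D'>x}\frac{(D',q)}{D'^2}\ll\frac{\tau(q)}x,\qquad
\sum_{m\ll Y^2}\frac{(m,q)}m\ll q^{o(1)}.
\]
Lemma \ref{count} with $r=D'$ then gives
\[
\sum_{w,w'}\frac{(D,q)\,b\,1_{D>R}}A
\ll q^{o(1)}Y^n\sum_{b\ll Y}\frac{(b,q)}{b^{n-1}}\Big(\frac{bY^{n-2}}R+1\Big)
\ll q^{o(1)}\frac{Y^{2n-2}}R .
\]
For the second term we fix $w$ and sum over $w'$ by Lemma \ref{count}, with
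$u=w$, $r=1$ and $d_0=\min(CY,C_1Y^2/(K|w|))$. This gives
\[
\sum_{\rm narrow}\frac1A
\ll\sum_w\frac Y{|w|}\Big(\frac{Y^{n-1}}{K|w|}+\log Y\Big)
\ll\frac{Y^{2n-2}}K+Y^n\log Y .
\]
As $K\ge R^5$ and $R\le Y^\kappa$, we conclude that $\cK_0$ satisfies
(\ref{goal}).

\subsection{The frequencies off the plane}
An integer vector off the plane is at distance at least $1/A$ from it. For
$n\ge4$ we have $A<X$, so $\cK_1=0$ and the proposition is proved. Let now
$n=3$. The right-hand side of (\ref{goal}) is then at least $Y^{6-2\kappa}$.

In $\cK_1$ we may drop the factors $\widetilde M$. Indeed, suppose that
$M(\theta)\ne0$ at a point of the support, with $\theta$ in the arc around
$a/r$. Then $|rk-aw+r\theta'w'|\ll RK/X$, so
$|(rk-aw)\wedge w'|\ll RKY/X=o(1)$. This integer vector therefore vanishes, and
$k$ lies in the plane. The same argument applies to $\theta'$.

Split $\cK_1$ according to the value of $l=k\cdot(w\times w')$. We have
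$0<|l|\le A/X\ll Y^\kappa$. There are $D$ classes of $k$ with a given $l$ if
$D\mid l$, and none otherwise. So the corresponding part $\cK_{1,l}$ is
$O(DX/A)=O(1)$. It remains to prove, for each $l$, that
\begin{equation}\label{goal2}
\sum_{w,w'}g(w)\overline{g(w')}\,\cK_{1,l}(w,w')\ll Y^{6-3\kappa+o(1)}.
\end{equation}

\medskip\noindent\textbf{Exceptional coordinates.}
We fix $(w_2,w_3,w_2',w_3')$ and put $\nu=w_2w_3'-w_3w_2'$. Write
$|\nu|=\nu_0\nu_1$, where $\nu_1$ is the product of the primes that divide
$\nu$ exactly once and do not divide $lqw_3w_3'(w_3'-w_3)$. We claim that
\begin{equation}\label{goodquad}
|\nu|\ge Y^{2-3\kappa},\qquad \nu_0\le Y^{18\kappa}
\end{equation}
for all but a proportion $Y^{-3\kappa+o(1)}$ of the quadruples.

Each value of $\nu$ is taken at most $Y^{2+o(1)}$ times. This gives the first
condition. It also shows that $\nu$ is a non-zero multiple of $r$ with
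probability at most $Y^{o(1)}/r$. So, outside the allowed proportion, the
squarefull part of $\nu$ is at most $Y^{6\kappa}$ and $(\nu,lq)\le Y^{3\kappa}$.

Next, $(\nu,w_3)\le(w_2,w_3)(w_3',w_3)$, which has mean $Y^{o(1)}$ for
$w_3\ne0$. The same holds for $(\nu,w_3')$. It holds for $(\nu,w_3'-w_3)$ as
well, because $\nu\equiv w_3(w_2-w_2')$ modulo $w_3'-w_3$. By Markov's
inequality these three gcds are at most $Y^{3\kappa}$ outside the allowed
proportion. The claim follows.

The exceptional quadruples satisfy (\ref{goal2}) by the bound
$\cK_{1,l}\ll1$. We assume (\ref{goodquad}) and estimate the sum $S$ over $w_1$
and $w_1'$.

\medskip\noindent\textbf{Phase and amplitude.}
Let $\mathbf e=(1,0,0)$. Every $k$ under consideration has the form
$\alpha w-\alpha'w'+(l/\nu)\mathbf e$. Hence $\cK_{1,l}=I\cdot F$, with
\begin{align*}
I&=X^3\iint\widehat\Psi\big(X((l/\nu)\mathbf e-\beta w+\beta'w')\big)\,
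e((\beta'-\beta)q)\,d\beta\,d\beta',\\
F&=\sum_{(\alpha,\alpha')\in\mathcal A}
1\big[\alpha w_1-\alpha'w_1'+l/\nu\in\Z\big]\,e((\alpha'-\alpha)q).
\end{align*}
Here $\mathcal A$ is the group of $(\alpha,\alpha')\in(\R/\Z)^2$ with
$\alpha w_i-\alpha'w_i'\in\Z$ for $i=2,3$. It has order $|\nu|$.

The last two coordinates confine $(\beta,\beta')$ to a region of area
$O(X^{-2}|\nu|^{-1})$, in which $|\beta|,|\beta'|\ll Y/(X|\nu|)$. So
$I\ll Y^{2\kappa}$, and the derivatives of $I$ in $w_1$ and $w_1'$ are
$O(Y^{-1+5\kappa})$.

By the Chinese remainder theorem $F=F_0F_1$, where $|F_0|\le\nu_0$ and $F_0$
depends only on $w_1,w_1'$ modulo $\nu_0$. The subgroup of $\mathcal A$ of
order $\nu_1$ consists of the points $y(w_3',w_3)/\nu_1$ with $y\bmod\nu_1$.
Put $z=w_3'w_1-w_3w_1'$. The condition on $y$ is $yz+l_1\equiv0\pmod{\nu_1}$,
for a unit $l_1$. Therefore
\[
F_1=1_{(z,\nu_1)=1}\;e(a\bar z/\nu_1),\qquad a=l_1q(w_3'-w_3),
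\]
where $\bar z$ is the inverse of $z$ and $a$ is a unit modulo $\nu_1$.

\medskip\noindent\textbf{Application of Weil's bound.}
Let $H=\lfloor Y^{1/3}\rfloor$. Substitute $w_1=x+\nu_0i$ and
$w_1'=x'+\nu_0j$, and average over $1\le i,j\le H$. For fixed $(x,x')$ the
factor $F_0$ is constant. Replacing $I$ by its value at $(x,x')$ changes $S$ by
$O(\nu_0^2HY^{1+5\kappa})=O(Y^{3/2})$. Two applications of the Cauchy-Schwarz
inequality remove the weights $g$ and give
\[
S\ll Y^{3/2}+\nu_0Y^{2\kappa}\sum_{x,x'\ll Y}\mathcal B(x,x')^{1/4},
\]
where, with $F_1(i,j)$ denoting the value at $(x+\nu_0i,x'+\nu_0j)$,
\[
\mathcal B=H^{-4}\sum_{i,i',j,j'}
F_1(i,j)\,\overline{F_1(i',j)}\;\overline{F_1(i,j')}\,F_1(i',j')\ge0 .
\]

The number $\mathcal B$ depends only on $z=w_3'x-w_3x'$ modulo $\nu_1$. The
lattice $\{z\equiv0\bmod\nu_1\}$ has index $\nu_1$ and contains the independent
vectors $(w_2,w_2')$ and $(w_3,w_3')$, which have length $O(Y)$. So each class
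$z$ arises from $O(Y^2/\nu_1)$ pairs $(x,x')$. By H\"older's inequality the sum
of $\mathcal B^{1/4}$ is $O(Y^2(\E_z\mathcal B)^{1/4})$, where $\E_z$ is the
mean over all $z\bmod\nu_1$.

In $\E_z\mathcal B$ the terms with $i=i'$ or $j=j'$ contribute $O(1/H)$. For
the other terms the sum over $z$ factors over the primes $p\mid\nu_1$. If
$p\nmid2(i-i')(j-j')$, the phase is, after a translation, a non-zero multiple
of
\[
\frac1z-\frac1{z+a_1}-\frac1{z+a_2}+\frac1{z+a_1+a_2},\qquad a_1a_2\ne0 .
\]
This function has a pole at $0$, so Weil's bound applies. At the remaining
primes we use the trivial bound. Since $\nu_1\ge Y^{2-21\kappa}$, we get
\[
\E_z\mathcal B\ll H^{-1}+H\nu_1^{-1/2+o(1)}\ll Y^{-1/3}.
\]
Hence $S\ll Y^{2-1/12+20\kappa}=Y^{2-5\kappa}$. This proves (\ref{goal2}) and
completes the proof of Proposition \ref{minor}.

\section{The major arcs}
Fix $\eta\in(0,\eps]$ and put $\rho=100\eps=1/(100n)$. Let $L$ be a large
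constant, and let $q$ be admissible and large in terms of $L$. Implied
constants may depend on $\Gamma,v_0,w_0,\eta$. They do not depend on $L$ unless
this is indicated.

\subsection{A random element of $\Gamma$}
Let $\Omega_j$ and $t_j$ be given by Lemma \ref{blocks} with $T=T_j$, where
\[
T_1=L,\qquad Z_j=t_1\cdots t_j,\qquad T_{j+1}=Z_j .
\]
Then $Z_j^2/\lambda\le Z_{j+1}\le Z_j^2$. We stop at an index $J$ with
$q^{1/20}<Z_J\le q^{1/10}$. For $j\le J$ put $R_j=Z_j^\rho$, and let $K_j$ be
the power of $2$ in $[R_j^5,2R_j^5)$.

We take two more sets from Lemma \ref{blocks}: a set $\Omega_*$ of size $t_*$
with $T=X/(C_LZ_J)$, and a set $\Omega_*'$ of size $t_*'$ with $T=Y/Z_J$. The
constant $C_L$ is chosen below. Define $T_0\asymp C_L$ by
\[
T_0\,Z_J^2\,t_*t_*'\,(v_0\cdot\Pi w_0)=2q/3 .
\]
Let $r_0=\lfloor R_1\rfloor!$, and let $M_0$ be an integer that is large in
terms of $L$. We choose $C_L$ so large that Lemma \ref{seed} provides, for each
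class $g$ of $\mathbb G$ modulo $r_0$ and each integer $i\in[M_0,2M_0)$, an
element $s_{g,i}\equiv g\pmod{r_0}$ of size $iT_0/M_0$ up to $1/M_0$.

Now choose, independently and uniformly, elements
$\gamma_j,\gamma_j'\in\Omega_j$ for $j\le J$, elements $\gamma_*\in\Omega_*$
and $\gamma_*'\in\Omega_*'$, and a pair $(g,i)$. Put $s=s_{g,i}$ and
\[
\gamma=\gamma_1\cdots\gamma_J\,\gamma_*\,s\,\gamma_*'\,
\gamma_J'\cdots\gamma_1',\qquad N=v_0\cdot\gamma w_0 .
\]
The errors in the sizes of the factors add up to $O(L^{-c})$. So the entries of
any partial product are comparable to the product of the sizes of its factors.
In particular $N\asymp q$.

The vectors $v^{(j)}=(\gamma_1\cdots\gamma_j)^tv_0$ and
$w^{(j)}=\gamma_j'\cdots\gamma_1'w_0$ are primitive and have norm
$\asymp Z_j$. By the Schottky property each of them determines its $j$ factors.
Since $\#\Omega_j\ge t_j^{\,n-2\eps}$, we have for every $y\in\Z^n$
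\begin{equation}\label{mass}
\Pb(v^{(j)}=y)\le Z_j^{-n+2\eps},\qquad
\Pb(w^{(j)}=y)\le Z_j^{-n+2\eps}.
\end{equation}
We study the quantities
\[
\mathcal M(R,K)=q\,\E\,\Phi_{R,K}(N-q).
\]

\subsection{The first scale}
\begin{lemma}\label{base}
If $L$ is large, then $\mathcal M(R_1,K_1)\gg1$.
\end{lemma}
\begin{proof}
Condition on all factors except $s$. Then $N/q=ai/M_0+O(1/M_0)$, where
$a=2/3+O(L^{-c})$ does not depend on $(g,i)$. The class of $N$ modulo $r_0$
depends only on $g$. By (\ref{Phi}) and the invariance of Haar measure, the
conditional expectation of $q\,\Phi_{R_1,K_1}(N-q)$ is
\[
\mathfrak S_{R_1}\int_1^2K_1\widehat\psi\big(K_1(ax-1)\big)\,dx
+O(R_1^2K_1^2/M_0).
\]
The integral is $1/a+O(1/K_1)$, because $1/a$ is close to $3/2$ and
$\int\widehat\psi=1$. The lemma follows from Lemma \ref{local}(b).
\end{proof}

\subsection{Widening the arcs}
\begin{lemma}\label{widen}
For $j<J$ we have
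$\mathcal M(R_j,K_{j+1})-\mathcal M(R_j,K_j)\ll Z_j^{-\rho/4}$.
\end{lemma}
\begin{proof}
Put $Z=Z_j$ and write $N=v\cdot w$, with $v=v^{(j)}$ and $w=Gw^{(j)}$, where
$G=\gamma_{j+1}\cdots\gamma_{j+1}'$ has entries $\asymp q/Z^2$. The vector
$x=Zw/q$ has entries $\asymp1$. We first show that, for $1\le U\le Z$ and every
$x_0\in\R^n$,
\begin{equation}\label{frost}
\Pb(|x-x_0|\le1/U)\ll Z^{4\eps}U^{-2}.
\end{equation}
The event restricts the direction of $w$ to a ball of radius $O(1/U)$. By Lemma
\ref{directions} this confines $\gamma_{j+1}$ to a fixed set of probability
$O(Z^{2\eps}/U)$. Given $G$, the first coordinate of $x$ confines $w^{(j)}$ to a
slab of width $O(Z/U)$. By (\ref{mass}) this has probability $O(Z^{2\eps}/U)$.
So (\ref{frost}) holds.

Let $\psi_1(t)=\psi(t/2)-\psi(t)$. The difference in the lemma is a sum, over at
most $R_j^2$ fractions $a/r$ and over the powers $U$ of $2$ with
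$K_j\le U<K_{j+1}$, of the terms
\[
\mathcal D=\int\psi_1(t/U)\;\E\,
e\big((a/r+t/q)(v\cdot w-q)\big)\,dt .
\]
We apply the Cauchy-Schwarz inequality in $v$, then (\ref{mass}), and then
Poisson summation with a weight $\Psi(v/Z)$ as in section 3.1. Let $\tilde w$
be an independent copy of $w$ and $\tilde x=Z\tilde w/q$. Since
$rU\ll Z^{11\rho}$, only the frequency $k=a(w-\tilde w)/r$ can contribute, and
only if it is integral. So
\[
|\mathcal D|^2\ll Z^{2\eps}\,\E\,\Big|\iint\psi_1(t/U)\psi_1(t'/U)\,
e(t'-t)\,\widehat\Psi(t'\tilde x-tx)\,dt\,dt'\Big| .
\]

Write $x=\mu\tilde x+x^\perp$ with $x^\perp\perp\tilde x$. The integrand is
supported where $|t|,|t'|\asymp U$, so it vanishes unless $|x^\perp|\ll1/U$.
Substitute $t'=\mu t+t''$. Then $t''=O(1)$ on the support. As a function of
$t$, the integrand is $e((\mu-1)t)$ times a function whose $m$th derivative is
$O_m(U^{-m})$. Integration by parts shows that the double integral is
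$O(U(1+U|x-\tilde x|)^{-3})$.

Summing dyadically with (\ref{frost}) we get
$\mathcal D\ll Z^{3\eps}U^{-1/2}$. The total is
$O(Z^{3\eps}R_j^2K_j^{-1/2})=O(Z^{3\eps-\rho/2})$.
\end{proof}

\subsection{Adding denominators}
\begin{lemma}\label{add}
For $j<J$ we have
$\mathcal M(R_{j+1},K_{j+1})-\mathcal M(R_j,K_{j+1})\ll Z_j^{-\rho/4}$.
\end{lemma}
\begin{proof}
Put $Z=Z_j$, $R=R_j$, $R'=R_{j+1}\le R^2$, $K=K_{j+1}\ll R^{10}$ and
$H=\lceil Z^{1/2}\rceil$. Condition on the matrix $G$ of the previous proof,
and write $v=v^{(j)}$, $w=w^{(j)}$. We have to bound the expectation of
\[
W(v,w)\,\Sigma(v,w),\qquad
W=K\widehat\psi\Big(K\Big(\frac{v\cdot Gw}q-1\Big)\Big),\qquad
\Sigma=\sum_{R<r\le R'}c_r(v\cdot Gw-q).
\]

Cut the box of side $O(Z)$ that contains $v$ and $w$ into cubes of $H^n$
lattice points. We claim that for two such cubes $Q,Q'$, and for
$|f|,|g|\le1$ supported on their primitive points,
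\begin{equation}\label{cubes}
\sum_{v\in Q,\,w\in Q'}f(v)g(w)\Sigma(v,w)\ll H^{2n}R^{-1/2}.
\end{equation}

Let $\phi_1,\phi_2,\dots$ be a real orthonormal basis of
$\bigoplus_{s\le R'}H_s$, with each element in some $H_s$. It has at most
$R'^{\,n+1}$ elements, and each is bounded by $R'^{\,n/2}$. By Lemma
\ref{local}(a),
\[
\Sigma(v,w)=\sum_{k,l}m_{kl}\,\phi_k(v)\,\phi_l(Gw),\qquad
\|(m_{kl})\|\ll R^{-1/2}.
\]
By M\"obius inversion, the number of primitive points of $Q$ in a primitive
class modulo $s$ is $H^n/\zeta(n)$ times the measure of that class in
$\mathcal P$, up to an error $O(H^{n-1}+Z)=O(H^{n-1})$. So the Gram matrix of
the $\phi_k$ on the primitive points of $Q$ has entries
$\zeta(n)^{-1}H^n\delta_{kl}+O(R'^{\,3n}H^{n-1})$. Since $R'^{\,4n+1}\le H$,
its norm is $O(H^n)$. Therefore
\[
\sum_k\Big|\sum_{v\in Q}f(v)\phi_k(v)\Big|^2\ll H^{2n}.
\]
The same holds for the $\phi_l(Gw)$ on $Q'$, because $G\in\SL_n(\Z)$ preserves
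the measure on $\mathcal P$ and the periods. This proves (\ref{cubes}).

On each pair of cubes that meets the support of $(v,w)$, replace $W$ by its
value $W_{Q,Q'}$ at one point of the support. This changes the expectation by
$O(R'^2K^2H/Z)=O(R^{24}Z^{-1/2})$. For $w$ in the support, the entries of $Gw$
are $\asymp q/Z$. So for fixed $Q'$ the argument of $\widehat\psi$ moves by
$\asymp KH/Z$ when $Q$ is shifted by one step along a coordinate axis. Hence
$\sum_Q|W_{Q,Q'}|\ll(Z/H)^n$. By (\ref{mass}) and (\ref{cubes}) the expectation
is $O(Z^{4\eps}R^{-1/2}+R^{24}Z^{-1/2})=O(Z^{-\rho/4})$.
\end{proof}

\section{The local-global principle}
We now combine the results of sections 3 and 4.

\begin{proof}[Proof of Theorem \ref{main}]
We have $\sum_jZ_j^{-\rho/4}\ll L^{-\rho/4}$. By Lemmas \ref{base},
\ref{widen} and \ref{add} we can therefore fix $L$ such that
$\mathcal M(R_J,K_J)\gg1$ for all large admissible $q$.

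Condition on $s$ and write $N=v\cdot w$, where
\[
v=(\gamma_1\cdots\gamma_J\gamma_*s)^tv_0,\qquad
w=\gamma_*'\gamma_J'\cdots\gamma_1'w_0 .
\]
These vectors are independent and primitive, with $|v|\asymp X$ and
$|w|\asymp Y$. As in (\ref{mass}), their point masses are
$O_L(X^{-n+2\eps})$ and $O(Y^{-n+2\eps})$. Moreover
$q^{\rho/20}\le R_J\le q^{\rho/10}\le Y^\kappa$. Proposition \ref{minor} gives
\[
q\,\Pb(N=q)-\mathcal M(R_J,K_J)\ll_Lq^{2\eps+o(1)}R_J^{-1/2}
\le q^{-\eps/2+o(1)} .
\]
Hence $\Pb(N=q)\gg1/q$, and $q$ is represented.

Given $s$, the word $\gamma$ determines all of its factors. So each element of
$\Gamma$ occurs with probability $O_L(q^{-\delta+\eta})$, and $q$ has
$\gg_Lq^{\delta-1-\eta}$ representations. Since $\eta$ is arbitrarily small,
the theorem follows.
\end{proof}

\begin{remark}
The theorem shows that in this range there are no reciprocity obstructions, in
contrast with the examples of \cite{RS} in $\SL_2(\Z)$. The assumption $n\ge3$
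is essential for our proof. Dispersion saves only if $X<Y^{n-1}$, and the
frequencies off the plane are few only if $X$ is almost $Y^2$ or larger. For
$n=3$ these conditions just meet, which is why Weil's bound is needed.
\end{remark}

\begin{remark}
The value of $\eps$ has not been optimized. A naive count suggests
$q^{\delta-1}$ representations as soon as $\delta>1$. We prove nothing in the
range $1<\delta\le n-\eps$.
\end{remark}

\section{Brun's algorithm}
Brun's algorithm is a Euclidean algorithm for several integers, see \cite{BLV}.
Given $x_0\ge x_1\ge x_2\ge0$ with $x_1>0$, it replaces $x_0$ by $x_0-mx_1$,
where $m=\lfloor x_0/x_1\rfloor$, and puts the three numbers in decreasing
order. It stops at $(\gcd(x_0,x_1,x_2),0,0)$. The numbers $m$ are the
\emph{partial quotients} of the triple. The following is the analogue of
Zaremba's conjecture.

\begin{corollary}
There is a constant $M$ such that for every $q\ge1$ there are integers
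$q\ge a\ge b\ge0$ with $\gcd(q,a,b)=1$ for which all partial quotients of
$(q,a,b)$ are at most $M$.
\end{corollary}

\begin{proof}
We index coordinates by $0,1,2$, with basis vectors $e_0,e_1,e_2$. The inverse
steps of the algorithm are
\[
B_{m,1}y=(my_0+y_1,\,y_0,\,y_2),\qquad B_{m,2}y=(my_0+y_2,\,y_0,\,y_1),
\]
with determinants $-1$ and $1$. They map the cone
$\mathcal C_1=\{y_0>y_1>y_2>0\}$ to pairwise disjoint subcones. Their
transposes send $u$ to $(mu_0+u_1,u_0,u_2)$ and $(mu_0+u_1,u_2,u_0)$. So they
map $\mathcal C_2=\{u_0>u_1>0,\ u_0>u_2>0\}$ to pairwise disjoint subcones.

\medskip\noindent\textbf{A Schottky semigroup.}
The matrix $B_{1,2}$ is primitive, and its Perron root satisfies
$\lambda^3=\lambda^2+1$. Its right and left Perron vectors are
$(\lambda^2,\lambda,1)\in\mathcal C_1$ and
$(\lambda^2,1,\lambda)\in\mathcal C_2$. So a large power $h$ of $B_{1,2}$ maps
$\overline{\mathcal C_1}\setminus\{0\}$ into $\mathcal C_1$, and $h^t$ maps the
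non-zero vectors of the dual cone of $\mathcal C_1$ into $\mathcal C_2$.

Let $P$ be the matrix with columns $(1,0,0)$, $(1,1,0)$, $(1,1,1)$, so that
$P\mathcal C=\mathcal C_1$. Let $\Gamma$ be generated by the matrices
$P^{-1}h\omega hP$, where $\omega$ runs over the words of length $\ell$ and
determinant $1$ in the $B_{m,j}$ with $m\le T$. By the above, $\Gamma$ is a
Schottky semigroup.

\medskip\noindent\textbf{The critical exponent.}
There are $\gg T^3$ primitive $x\in\mathcal C_1$ with $x_0\le T$. The algorithm
writes each of them as $\omega e_0$ for a word $\omega$ with $m\le T$. The
length of $\omega$ is $O(\log T)$, since the largest entry is at least halved
every three steps.

We also have $\|\omega\|\ll T$. Indeed, the top row of $\omega$ lies in
$\overline{\mathcal C_2}$ and so is bounded by $x_0$. The other rows are then
bounded because $\omega$ is non-negative and maps $(3,2,1)$ into
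$\mathcal C_1$.

After prefixing a bounded number of letters, we find $\gg T^3/\log T$ words of
norm $O(T)$ and determinant $1$ with a common length $\ell\ge3$. For this
$\ell$ we get $\delta\ge3-o(1)$ as $T\to\infty$. Fix $T\ge2$ such that
$\delta>3-\eps$.

\medskip\noindent\textbf{Admissibility.}
Let $E_{ij}=I+e_ie_j^t$. For $i=1,2$ we have
\[
B_{1,i}^{-1}B_{2,i}=E_{i0},\qquad
B_{1,i}^{-1}E_{10}B_{1,i}=E_{i0}^{-1}E_{0i}E_{i0}.
\]
Both matrices are of the form $\omega^{-1}\tilde\omega$, for two of our words
that differ in one of their last two letters. The $E_{i0}$ and $E_{0i}$
generate $\SL_3(\Z)$, so $\Gamma$ generates $\SL_3(\Z)$ as a group. Hence
$\Gamma$ is Zariski dense and every integer is admissible.

\medskip
Apply Theorem \ref{main} with $v_0=w_0=(1,1,1)$. Then $v_0=P^te_0$ and
$Pw_0=(3,2,1)$. So every large $q$ is the first coordinate of a vector
$\omega(3,2,1)$, where $\omega$ is a word with $m\le T$. On this vector the
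algorithm retraces $\omega$ and then ends with the quotients $1,2,1$. For the
finitely many remaining $q$ we take $(q,1,0)$ and enlarge $M$.
\end{proof}

\end{document}
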